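\documentclass[final]{siamltex}
\usepackage{amsmath,amssymb}
\newtheorem{cor}{Corollary}[section]
\newtheorem{rem}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\Rey}{\mathrm{Re}}
\newcommand{\We}{\mathrm{We}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dv}{\mathrm{div}\,}
\newcommand{\db}{\bar\partial}
\newcommand{\cA}{\mathcal A}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\fin}{\hfill$\Box$\medskip}

\title{Finite time blow-up for two-dimensional viscoelastic fluid flows of Giesekus and Phan-Thien--Tanner type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider incompressible viscoelastic fluids with positive solvent viscosity whose extra-stress obeys the Giesekus law or the linear Phan-Thien--Tanner law. These laws add to the Oldroyd-B law a quadratic damping, which bounds the stress by a multiple of the past velocity gradients. We show that this does not prevent singularities, even in dimension two. Assume that the solvent viscosity or the coefficient of the quadratic term is small enough. Then, for all Reynolds and Weissenberg numbers, there are unforced periodic strong solutions that blow up in finite time. Their conformation tensor is positive definite and their initial stress belongs to $W^{1,2+\eps}$. The stress and the velocity gradient both behave like $(|x|^\eps+T-t)^{-1}$. The proof uses a high-frequency instability of a sheared stagnation point flow and a stabilized recursion over infinitely many scales.
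\end{abstract}

\section{Introduction, main results and notations}
We ask whether a regular planar flow of a viscoelastic fluid can become singular in finite time. The fluid is homogeneous and incompressible, it fills the torus $\T^2=\R^2/(2\pi\mathbb Z)^2$, and no external force acts on it. In dimensionless variables, the velocity $u$, the pressure $\pi$ and the elastic extra-stress $\tau$ satisfy
\begin{equation}\label{sys}
\left\{\begin{array}{l}
\Rey\,(u_t+u\cdot\nabla u)-(1-\omega)\Delta u+\nabla\pi=\dv\tau,\qquad \dv u=0,\\[2mm]
\We\,(\tau_t+u\cdot\nabla\tau-\nabla u\,\tau-\tau\nabla u^T)+\tau+\dfrac{\alpha\We}{\omega}\,Q(\tau)=2\omega\,\mathbf D[u].
\end{array}\right.
\end{equation}
Here $\mathbf D[u]$ is the symmetric part of $\nabla u$, $\Rey>0$ and $\We>0$ are the Reynolds and Weissenberg numbers, and $\omega\in(0,1)$ is the share of the viscosity due to the polymer. The case $\alpha=0$ is the Oldroyd-B model. We treat its two classical quadratic corrections:
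\[
\begin{array}{lll}
Q(\tau)=\tau^2,&0<\alpha\le1&\mbox{(Giesekus \cite{Gi})},\\[1mm]
Q(\tau)=(\mathrm{tr}\,\tau)\,\tau,&0<\alpha\le1/2&\mbox{(Phan-Thien and Tanner \cite{PTT})}.
\end{array}
\]
A state is physically admissible when the conformation tensor $\mathbf C=I+(\We/\omega)\tau$ is positive definite.

For Oldroyd fluids, strong solutions exist locally in time, and globally for small data \cite{GS,FGO,CM}. Molinet and Talhouk \cite{MT} proved that they converge to Navier--Stokes flows as $\We\to0$. They deduced that planar flows are globally regular when $\We$ is small in terms of the data. Without smallness, global regularity in the plane is known when stress diffusion is added \cite{CK}, and for some laws under which the stress is a priori bounded \cite{Ch}. Recent continuation criteria are given in \cite{Pe}.

The models (\ref{sys}) lie between the Oldroyd-B model and the models with bounded stress. The quadratic term yields an $L^2$ bound on $\tau$, and global weak solutions exist \cite{Ma,BLLM}. Along particle paths it also yields
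\[
\|\tau(t)\|_{L^\infty}\lesssim 1+\|\tau_0\|_{L^\infty}+\sup_{t'\le t}\|\nabla u(t')\|_{L^\infty}.
\]
The elastic stress is thus no larger than a viscous one, and one might expect planar flows to stay regular for every $\We$, as Newtonian flows do. We prove that this is false when
\begin{equation}\label{beta}
\beta=\frac{\omega}{\alpha(1-\omega)}
\end{equation}
is large. We know of no earlier singularity result for these two models with solvent viscosity. The construction has three ingredients:

$\bullet$ A steady linear flow on which plane waves grow while their frequency decreases, and then decay while it increases. A continuous supply of such waves at one scale increases the strain rate at all smaller scales.

$\bullet$ A feedback rule for the amplitudes of the waves, which keeps this amplification stable through infinitely many scales.

$\bullet$ A solvability theorem for the linearized equation, in which the initial value is one of the unknowns.

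\smallskip
Several ideas come from earlier work. Plane waves on linear viscoelastic flows were studied by Lagnado, Phan-Thien and Leal \cite{LPL}. The accumulation of small contributions over many scales, with a small H\"older exponent, is the principle of Elgindi's blow-up for the Euler equations \cite{El}. Our limiting profile is akin to Meyers' singular solutions of elliptic equations \cite{Me}. Cascades in which each layer amplifies the next were developed by C\'ordoba, Mart\'inez-Zoroa and Zheng \cite{CMZ}; see \cite{Da,Zh} for recent unforced constructions. The quadratic form of Section~3 is an escape function in the sense of \cite{FS}.

\subsection{Function spaces and notations}
We identify $\R^2$ with $\C$ and set $\partial=(\partial_1-i\partial_2)/2$ and $D_t=\partial_t+u\cdot\nabla$. The gradient of a divergence-free field $u$ is described by a real rotation rate $\Omega$ and a complex strain rate $d$:
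\[
\partial u=i\Omega,\qquad \db u=d .
\]
The Beurling transform $S=\partial\db^{-1}$ has symbol $\bar\xi/\xi$ and annihilates constants. We set $Jg=\overline{Sg}$, so that $J\db F=\db\bar F$. Parity always refers to $x\mapsto-x$.

On $\T^2$, $|x|$ is the distance to $0$ and $\langle F\rangle$ is the mean of $F$. Let $O_0=\{|x|>1/e\}$ and $O_k=\{e^{-k-1}<|x|<e^{1-k}\}$ for $k\ge1$. We use the seminorms
\[
[g]_k=e^{-k}\Bigl(\frac1{|O_k|}\int_{O_k}|g|^r\,dx\Bigr)^{1/r},
\]
where the exponent $r>2$ is close to $2$ and depends only on $\beta$.

The construction depends on parameters
\begin{equation}\label{order}
1\gg\eta\gg\delta\gg L^{-1}\gg N^{-1}\gg\eps\gg M^{-1}\gg M_1^{-1}\gg T ,
\end{equation}
each chosen small enough in terms of those to its left. The first five depend only on $\beta$. In the proofs, $c$, $C$ and the constants in $\lesssim$, $\simeq$, $O(\cdot)$ depend only on $\beta$. A constant $C_*$ may also depend on $\Rey,\We,\alpha$ and on the first five parameters. A constant $C_M$ may in addition depend on $M$. None of them depends on $T$.

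The expected size of the solution, and a weight describing its regularity at the origin, are
\[
a(x,t)=\min\Bigl(|x|^{-\eps},\frac N{T-t}\Bigr),\qquad W(x,t)=|x|^\eps a(x,t).
\]
For their discrete versions we set $\lambda_k=e^{\eps k}$ and $t_k=T-N/\lambda_k$. We let $a_k(t)=\lambda_k$ for $t\ge t_k$, $a_k(t)=N/(T-t)$ for $t<t_k$, and $W_k=a_k/\lambda_k$. These sequences change by a factor at most $e^\eps$ from one index to the next, and
\begin{equation}\label{sums}
\eps\sum_{j\le k}a_jW_j\lesssim a_k,\qquad \eps\sum_{j:\,t_j>t}W_j\lesssim1,\qquad W_k\ge e^{-\eps k}\ \mbox{ on }[0,T].
\end{equation}

A \emph{strong solution} on $[0,T)$ is a solution of (\ref{sys}) such that, for some $s>2$ and all $T'<T$,
\[
u\in L^\infty(0,T';W^{2,s})\cap W^{1,\infty}(0,T';L^s),\qquad \tau\in L^\infty(0,T';W^{1,s}).
\]

\subsection{Main results}
\begin{theorem}\label{main}
There is an absolute constant $\beta_0$ with the following property. Consider either of the two models (\ref{sys}) with $\beta\ge\beta_0$, and let $\eps>0$ be small enough in terms of $\beta$. For all $\Rey,\We>0$ and every sufficiently small $T>0$, there are data
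\[
u_0\in W^{2,2+\eps}(\T^2),\qquad \tau_0\in W^{1,2+\eps}(\T^2),\qquad \dv u_0=0,\qquad \mathbf C_0\ge I,
\]
for which (\ref{sys}) has a unique strong solution on $[0,T)$. Its conformation tensor is positive definite, and on $\T^2\times[0,T)$
\begin{equation}\label{rate}
1+|\tau(x,t)|\;\simeq\;1+|\nabla u(x,t)|\;\simeq\;\frac1{|x|^\eps+T-t},
\end{equation}
with constants depending on the parameters but not on $(x,t)$. In particular the solution blows up at the origin at time $T$.
\end{theorem}

A change of time scale and a trivial extension in $x_3$ give the following.

\begin{cor}\label{coro}
Let $\beta\ge\beta_0$, $\Rey,\We>0$ and $s<\infty$. On $\T^2$ and on $\T^3$ there are strong solutions of (\ref{sys}), with positive definite conformation tensor, that blow up in finite time and for which $\|u_0\|_{W^{1,s}}+\|\tau_0\|_{L^s}$ is arbitrarily small.
\end{cor}

\begin{rem}
The condition $\beta\ge\beta_0$ holds for every $\alpha$ if the solvent viscosity is small enough, and for every $\omega$ if $\alpha$ is small enough. The quadratic term is not a perturbation in the proof: it balances the stretching at leading order up to the blow-up time.
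\end{rem}

\begin{rem}
The fields $\nabla u_0$ and $\tau_0$ are H\"older continuous. We do not obtain $C^\infty$ data, we do not compute $\beta_0$, and we make no claim for small $\beta$.
\end{rem}

\subsection{Sketch of the proof of Theorem \ref{main}}
At high strain rates the stress is nearly of rank one, and at small scales inertia is negligible. The resulting system has a homogeneous steady state in which the flow is a stagnation point flow plus a shear. Rotations and positive multiples of this state are again steady states. On the annulus $O_k$ our solution is close to one of them, of size $a_k(t)$.

The passage from $O_k$ to $O_{k+1}$ is produced by a layer $F_k$ of plane waves, of relative amplitude $\eps$ and wavelength $e^{-k}$. This layer is switched on at time $t_k$. There are two families of waves, and their two amplitudes let us multiply the state by $e^\eps$ while preserving its shape (Section~2). The errors made at one scale are functions of time. Since the strain rate increases with $k$, they eventually look slowly varying, and a feedback then removes them.

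The sum of the layers is only an approximate solution. Its error cannot be corrected by solving forward in time from zero data, because the background is unstable. We construct instead a right inverse of the linearized operator which also selects the initial value (Section~3). A fixed point argument then gives an exact solution (Section~4).

\section{Plane waves on a linear flow}
\subsection{Complex form of the equations}
Set $c_0=\alpha/\We$, $\nu=(1-\omega)/\Rey$ and $\sigma=c_0\mathbf C$. We describe $\sigma$ by its smallest eigenvalue $p$ and its traceless part $q=(\sigma_{11}-\sigma_{22})/2+i\sigma_{12}$, so that $\mathrm{tr}\,\sigma=2(p+|q|)$. We look for solutions with $q=e^z$, and we put $E=d\,\bar q/|q|$. For both laws the traceless part of the stress equation reads
\[
D_tq=2i\Omega q+2(p+|q|)(d-q)+(2c_0-\We^{-1})q .
\]
Hence (\ref{sys}) becomes, with a new pressure,
\begin{eqnarray}
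&&u_t+u\cdot\nabla u=\nu(\Delta u-\nabla\pi+2\beta\,\partial q),\qquad\dv u=0,\label{equ}\\
&&D_tz=2i\Omega+2E-2|q|+\ell,\qquad \ell=2p\,(d/q-1)+2c_0-\We^{-1},\label{eqz}\\
&&D_tp=-2p\,\Re E-(p-c_0)(\We^{-1}+\mathcal N).\label{eqp}
\end{eqnarray}
Here $\mathcal N=p-c_0$ for the Giesekus law and $\mathcal N=2(p-c_0+|q|)$ for the Phan-Thien--Tanner law.

Let $U[q]$ be the divergence-free, mean-zero solution of $\Delta U-\nabla\pi+2\beta\partial q=0$. This equation gives $\pi-2i\Omega_U=\beta Sq$, so
\begin{equation}\label{stokes}
\Omega_U=-\tfrac\beta2\,\Im Sq,\qquad d_U=iS^{-1}\Omega_U .
\end{equation}
If $q=e^z$ and $u=U[q]+R$, differentiation gives the identity
\begin{equation}\label{ident}
\db\bigl(D_tz-2i\Omega-2E+2|q|\bigr)=(D_t-\cA)\db z-2i\db\Omega_R-2\frac{\bar q}{|q|}\db d_R ,
\end{equation}
where $\cA=\cA[\Omega,d,q]$ is the real-linear operator
\begin{equation}\label{defA}
\cA g=i\Omega g-d\,Sg-\frac\beta2\Bigl(1+\frac{\bar q}{|q|}S^{-1}\Bigr)(1-J)S(qg)-E(1-J)g-|q|(1+J)g .
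\end{equation}

Suppose now that $u$ is linear in $x\in\R^2$ and that $q=e^z=me^{2i\varphi}$ depends only on $t$. We do not assume that this state solves (\ref{eqz}). We record its defect
\begin{equation}\label{defrho}
\rho=z'-(2i\Omega+2E-2m),\qquad\kappa=\tfrac12\Im\rho .
\end{equation}
Perturb $z$ by a wave $F=f(t)\Psi(\xi(t)\cdot x)$, where $f$ is complex, $\xi=|\xi|e^{i(\theta+\varphi)}$, and $\Psi$ is real with spectrum away from $0$. By (\ref{stokes}), the first variations of $\Omega$ and $d$ are
\begin{equation}\label{resp}
m\Gamma\,\Psi\quad\mbox{and}\quad iq\,\Gamma e^{2i\theta}\,\Psi,\qquad\mbox{where }\ \Gamma=-\tfrac\beta2\,\Im(e^{-2i\theta}f).
\end{equation}
The wave solves the linearization of (\ref{eqz}) without $\ell$, and therefore $(D_t-\cA)\db F=0$, provided that
\begin{equation}\label{mode}
\left\{\begin{array}{l}
\theta'=-\Im(Ee^{-2i\theta})-\Im E-\kappa,\qquad(\log|\xi|)'=-\Re(Ee^{-2i\theta}),\\[1mm]
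f'=2im\Gamma\,(1+e^{2i\theta})-2iE\,\Im f-2m\,\Re f .
\end{array}\right.
\end{equation}
Our reference state is
\begin{equation}\label{ref}
q=1,\qquad d=Z:=1+3i,\qquad\Omega=-3 .
\end{equation}
It has $\rho=0$, and its velocity gradient has eigenvalues $\pm1$.

\subsection{The two families of waves}
For the state (\ref{ref}), $Y=\tan\theta$ solves $Y'=2(Y-3)$. Modulo $\pi$, the angle thus has a source $\arctan3$ and a sink $\pi/2$. They are joined by the two orbits $\theta^\pm$ given by $Y=3\pm e^{2t}$.

\begin{lemma}\label{waves}
For the state (\ref{ref}) and all sufficiently large $\beta$, the following hold.

{\rm(i)} At the sink, $(\log|\xi|)'=1$ and the equation for $f$ has the double eigenvalue $-2$. At the source, $(\log|\xi|)'=-1$ and the eigenvalues satisfy $\varsigma_-<-2$ and $1<\varsigma_+<2$.

{\rm(ii)} Along $\theta^\pm$, let $f^\pm\ne0$ be the solution that decays as $t\to-\infty$; it is unique up to a real factor. Then the two complex numbers $\gamma_\pm=\int_\R(\Re f^\pm-i\Gamma^\pm)\,dt$ are linearly independent over $\R$.
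\end{lemma}

{\it Proof.} With $f=f_1+if_2$ the equations are
\[
f_1'=-\frac{4Y\Gamma}{1+Y^2}+6f_2-2f_1,\quad f_2'=\frac{4\Gamma}{1+Y^2}-2f_2,\quad\Gamma=\frac\beta2\,\frac{2Yf_1+(Y^2-1)f_2}{1+Y^2}.
\]
The statements on the sink and on $|\xi|$ are immediate. Note that $(f_1+Yf_2)'=-2f_1$. Use $X=Y-3=\pm e^{2t}$ as the variable, and set
\[
G=Xf_2,\qquad n=X(f_1+Yf_2),\qquad w=2Yn-(1+Y^2)G .
\]
Then
\begin{equation}\label{Gn}
XG_X=\frac{\beta w}{(1+Y^2)^2},\qquad Xn_X=YG,\qquad Xw_X=2Xn+6YG-\frac{\beta w}{1+Y^2}.
\end{equation}
The exponents $j$ of $(G,n)$ at $X=0$ solve $100j^2+10\beta j-18\beta=0$, and $\varsigma=2(j-1)$. One root is negative, and the other lies in $(3/2,9/5)$ when $\beta>75$. This proves (i).

The solutions $f^\pm$ decay exponentially at both ends. Let $G_\infty$ be the limit of $G$ as $t\to+\infty$, and let $I=\int(10/X+X)\,dG$, integrated in the direction of increasing $t$. The formulas above give
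\[
\int f_1\,dt=-\tfrac12G_\infty,\qquad\int\Gamma\,dt=\tfrac14(I+6G_\infty).
\]
It suffices to show that $G_\infty\neq0$ and that $I/G_\infty$ has opposite signs on the two orbits. We take $n>0$ near $X=0$.

For $X>0$, the functions $n,G,w$ are positive near $0$, and (\ref{Gn}) keeps them positive. So $G$ increases and $I/G_\infty>0$.

For $X<0$, the ratio $y=G/n$ solves
\[
Xy_X=\frac\beta{1+Y^2}(y_0-y)-Yy^2,\qquad y_0=\frac{2Y}{1+Y^2},
\]
and $y(0)=j/3$ tends to $y_0(0)=3/5$ as $\beta\to\infty$. On a bounded interval $[-X_0,0]$, the functions $y_0\pm c$ are barriers for any $c>0$ once $\beta$ is large. Hence $y\to y_0$ uniformly there. Normalize $n(-1)=1$. Then $(n,G)\to(n_0,y_0n_0)$ uniformly on bounded intervals, where $X\partial_Xn_0=Yy_0n_0$, and $G=O(|X|^{3/2})$ near $0$ uniformly in $\beta$.

As $X\to-\infty$ we have $n_0\sim c_1X^2$ and $y_0n_0\sim2c_1X$ for some $c_1>0$. Integration by parts shows that the partial integral $I(X)$ converges locally uniformly, as $\beta\to\infty$, to a function equivalent to $c_1X^2$. Fix a large $X_0>6$ and then take $\beta$ large. On $[-2X_0,-X_0]$ we have $n>0$, $G<0$ and $I(X)>0$, and also $G(-2X_0)<G(-X_0)$. So $w<0$ at some point $X_1$ of this interval.

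Beyond $X_1$, as long as $w<0$, $G$ decreases and $n$ increases with $t$. At a zero of $w$ we would have $Xw_X=2n\bigl(X+6Y^2/(1+Y^2)\bigr)<0$, so $w$ stays negative. Hence $G_\infty<0$ and $I\ge I(X_1)>0$. \fin

From now on $\beta$ is fixed as in Lemma \ref{waves}. This defines $\beta_0$.

\subsection{Waves on a perturbed flow}
We now take $E=Z+e$ and $m=1+\mu$ in (\ref{mode}). We measure $b=(e,\mu,\kappa)$ in the norm $\|b\|=\sup_{t\in\R}\int_t^{t+1}|b|$. Fix $\psi\in C_c^\infty(\R)$ with $\psi\ge0$ and $\int\psi=1$.

\begin{lemma}\label{pert}
If $\|b\|$ is small, (\ref{mode}) has solutions $(\theta,|\xi|,f)^{s,\pm}$ on $\R$, labelled by $s\in\R$, which for $b=0$ are the translates by $s$ of those of Lemma \ref{waves}. The construction commutes with time translations and has the following properties.

{\rm(i)} $(1+|\xi|)|f|\lesssim e^{-c|t-s|}$.

{\rm(ii)} The solutions are smooth in $s$. The $s$-derivatives of order $j\ge0$ of $(\theta,\log|\xi|,f)$ are bounded by $C_je^{C_j|t-s|}$, and $|\xi|^2|\partial_s\theta|\simeq1$.

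{\rm(iii)} For $s=0$ and some $\varsigma>1$, the map $b\mapsto(\theta,e^{\varsigma|t|}f)\in L^\infty$ is smooth. Its differential at $0$ in the direction $b$ is bounded at time $t$ by $Ce^{c|t|}\int e^{-c|t'|}|b(t')|\,dt'$, with $c<1/2$.
\end{lemma}

{\it Proof.} Fix $\varsigma\in(1,\varsigma_+)$. We look for $\theta-\theta^\pm(\cdot-s)$ and $e^{\varsigma|t-s|}f$ in the space of bounded functions whose derivative has finite norm $\|\cdot\|$. We require the three averages
\[
\int\psi(t-s)\theta\,dt,\qquad\int\psi(t-s)\log|\xi|\,dt,\qquad\int\psi(t-s)\,\Re\bigl(f\,\overline{f^\pm(t-s)}\bigr)\,dt
\]
to keep their unperturbed values.

The linearized equations for $\theta$ and $f$ form a triangular system. Each has an exponential dichotomy on both half-lines in these weighted spaces, and each is entirely stable at $+\infty$. By variation of constants each is onto, with kernel spanned by $(\theta^\pm)'$ and by $f^\pm$ respectively. The normalizations remove these kernels. The implicit function theorem gives the solutions, locally unique and smooth in $b$. They are smooth in $s$, since $s$ enters only through the normalizations. The linearized system remains invertible if an additional growth $e^{c|t|}$ is allowed, which gives (iii).

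Next, $|\xi|\lesssim e^{(1+C\|b\|)|t-s|}$, which gives (i). Finally, $|\xi|^2\partial_s\theta$ is independent of $t$ by (\ref{mode}), and at $t=s$ it is close to its nonzero unperturbed value. \fin

We superpose these waves with the real amplitudes
\begin{equation}\label{feed}
(c_+,c_-)(s)=c^*+K\,(\psi*e)(s),
\end{equation}
where $c^*\in\R^2$ and $K:\C\to\R^2$ is real-linear. Set
\[
(\Phi,\Lambda,\Xi)(t)=\sum_\pm\int c_\pm(s)\,(f,\ \Gamma,\ i\Gamma e^{2i\theta})^{s,\pm}(t)\,ds,\qquad\cG=m\Xi-iE\,\Im\Phi .
\]
By (\ref{resp}), $\Phi$, $m\Lambda$, $q\Xi$ and $\cG$ are the resulting variations of $z$, $\Omega$, $d$ and $E$ at the origin when $\Psi(0)=1$. By (\ref{mode}),
\begin{equation}\label{Phi}
\Phi'=2im\Lambda+2\cG-2m\,\Re\Phi .
\end{equation}
Put $\tilde\mu=\mu-k_*\ast\Re e$, where $k_*(t)=2e^{-2t}\mathbf 1_{t>0}$.

\begin{lemma}\label{control}
One can choose $c^*$ and $K$ so that
\begin{eqnarray*}
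\cG(t)&=&Z-i\gamma_0e(t)+(\cM*e)(t)\\
&&+\,O\Bigl(\|b\|^2+|e(t)|^2+|\mu(t)|^2+|\tilde\mu(t)|+\int e^{-c|t-t'|}(|\tilde\mu|+|\kappa|)\,dt'\Bigr).
\end{eqnarray*}
Here $\gamma_0\in\R$, $\cM$ is a real $2\times2$ matrix kernel with $|\cM(t)|\lesssim e^{-c|t|}$, and $\int\cM$ is multiplication by $i\gamma_0$. Moreover $|\Phi'(t)|\lesssim\|b\|+|e(t)|+|\mu(t)|$.
\end{lemma}

{\it Proof.} For $b=0$ the functions $\Phi,\Lambda,\Xi$ are constant, and (\ref{Phi}) gives $\cG=\gamma_+c^*_++\gamma_-c^*_-$. By Lemma \ref{waves} we can make this equal to $Z$. Let $\gamma_0$ be the corresponding value of $\Im\Phi$.

By Lemma \ref{pert}, the map $b\mapsto(\Phi,\Lambda,\Xi)\in L^\infty$ is smooth and commutes with translations. Its differential at $0$ is bounded at time $t$ by $C\int e^{-c|t-t'|}|b|\,dt'$. It is therefore convolution with an exponentially decaying kernel. Substituting $\mu=k_*\ast\Re e+\tilde\mu$ gives the expansion, and (\ref{Phi}) gives the bound on $\Phi'$. The feedback adds to $\int\cM$ the map $e\mapsto\sum_\pm\gamma_\pm(Ke)_\pm$. By Lemma \ref{waves} this can be any real-linear map of $\C$. \fin

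The deviations from the reference state will pass from one scale to the next through the operators
\[
P_ke=e+\eps\bigl(-(1+i\gamma_0)e+\cM_k*e\bigr),\qquad\cM_k(t)=\lambda_k\cM(\lambda_kt).
\]

\begin{lemma}\label{stable}
There is $C_1\ge1$ such that $\|P_{k+n-1}\cdots P_k\|_{L^\infty\to L^\infty}\le C_1e^{-n\eps/3}$ for all $k$, $n$ and all small $\eps$.
\end{lemma}

{\it Proof.} Write $\cM=\cM'+\cM''$, where $\|\cM'\|_{L^1}\le1/4$ and $\cM''\in L^1$ has spectrum in some $[-\nu_1,\nu_1]$. Let $P_k'$ be the operator built with $\cM'$. Its norm is at most $1-\eps/2$.

Take a Schwartz function $\varpi$ with $\hat\varpi=1$ near $0$, and put $\varpi_h(t)=h\varpi(ht)$. Then $\|\cM*\varpi_h-\varpi_h\int\cM\|_{L^1}\to0$ as $h\to0$. Since $\int\cM=i\gamma_0$, there is $\nu_0\in(0,\nu_1)$ such that $P_l$ has norm at most $1-\eps/2$ on functions with spectrum in $[-\nu_0\lambda_l,\nu_0\lambda_l]$. Now
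\[
P_{k+n-1}\cdots P_k=P'_{k+n-1}\cdots P'_k+\eps\sum_{j=k}^{k+n-1}P_{k+n-1}\cdots P_{j+1}\,(\cM_j''*)\,P'_{j-1}\cdots P'_k .
\]
In the $j$-th term, the factors $P_l$ act on functions with spectrum in $[-\nu_1\lambda_j,\nu_1\lambda_j]$. All but $1+\eps^{-1}\log(\nu_1/\nu_0)$ of them have norm at most $1-\eps/2$, and the others have norm at most $1+C\eps$. The total is at most $C(1+n\eps)e^{-n\eps/2}$. \fin

\section{The linearized equation}
We first collect the tools. The following quantitative form of Shneiberg's theorem is proved in \cite[Theorem A.1]{ABES}.

\begin{theorem}\label{shn}
Let $X_\vartheta=[X_0,X_1]_\vartheta$ be a complex interpolation scale. Suppose that an operator has norm at most $B$ on $X_0$ and on $X_1$, and has an inverse of norm at most $B$ on $X_{1/2}$. Then it is invertible on $X_\vartheta$ for $|\vartheta-1/2|\le\vartheta_0(B)$. The norm of the inverse is bounded in terms of $B$, and the inverses agree on $X_\vartheta\cap X_{1/2}$.
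\end{theorem}

\begin{lemma}\label{tools}
The following estimates hold, the first one for any exponent in $[4/3,4]$ in place of $r$:
\begin{eqnarray}
&&[S^{\pm1}g]_k\lesssim\sum_je^{-|j-k|}[g]_j,\label{CZ}\\
&&\mathop{\rm osc}_{O_k}F\lesssim[\nabla F]_k,\qquad\sup_{O_k}|F-\langle F\rangle|\lesssim\sum_{j\le k}[\nabla F]_j+\sum_je^{-2j}[\nabla F]_j .\label{Mor}
\end{eqnarray}
If $|x||\nabla F|\le h$ with $h$ small, then $\|e^FS^{\pm1}e^{-F}-S^{\pm1}\|_{L^2\to L^2}\lesssim h$. On odd functions, for $u$ odd,
\begin{equation}\label{comm}
[D_t,S]=S\,d\,S-\bar d-i\Omega S-iS\,\Omega .
\end{equation}
\end{lemma}

{\it Proof.} Estimate (\ref{CZ}) follows from the boundedness of $S^{\pm1}$ on Lebesgue spaces and the kernel bound $C|x-y|^{-2}$. Estimate (\ref{Mor}) is Morrey's inequality, summed over the annuli. The kernel of $e^FS^{\pm1}e^{-F}-S^{\pm1}$ is $O(h|x|^{-1}|x-y|^{-1})$ when $|x|\simeq|y|$. Otherwise it is $O\bigl(h\max(|x|,|y|)^{-3/2}\min(|x|,|y|)^{-1/2}\bigr)$. Schur's test with the function $|x|^{-1}$ applies. For (\ref{comm}), apply $\partial=S\db$ to $u\cdot\nabla\db^{-1}g$. \fin

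\begin{proposition}\label{linear}
Given $C_0$, there are $\eta_0>0$ and $r_0>2$ such that the following holds for $2<r\le r_0$, $T\le1$, and $\eps+N^{-1}$ small enough. Let $u$ be odd and divergence-free, and let $q$ and a real function $\varphi$ be even, with
\begin{equation}\label{hyp}
\begin{array}{l}
|\nabla u|\le C_0a,\qquad|q-ae^{2i\varphi}|\le\eta_0a,\qquad|x||\nabla\varphi|\le\eta_0,\\[1mm]
|\Omega+3a|+|d-Zae^{2i\varphi}|+|D_t\varphi|\le\eta_0(a+T^{-1}).
\end{array}
\end{equation}
Let $\cR$ be odd with $[\cR(t)]_k\le W_k(h_1a_k+h_2)$. Then $(D_t-\cA)g=\cR$ has an odd solution on $\T^2\times(0,T)$ such that, for all $k$ and $t$,
\[
[g(t)]_k\lesssim W_k\,(h_1+h_2T^{1/r}).
\]
\end{proposition}

No initial value is prescribed. The proof takes the next two subsections.

\subsection{Estimate in $L^2$}
For the state (\ref{ref}), $\cA$ is a Fourier multiplier on $\R^2$-valued functions. Its symbol $A(\theta)$ is a real matrix and a trigonometric polynomial in $2\theta$. The amplitude of $\db F$ is proportional to $\xi f$. By Lemma \ref{waves}(i), $A$ therefore has the double eigenvalue $-1$ at the sink, and the nonzero real eigenvalues $\varsigma_\pm-1$ at the source. Write the equation for the angle as $\theta'=\Theta(\theta)$.

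We claim that there is a symmetric matrix $H(\theta)$, a trigonometric polynomial in $2\theta$, such that
\begin{equation}\label{escape}
\Pi[H]:=\Theta H'-AH-HA^T\ge3I .
\end{equation}
Lyapunov's theorem gives a constant symmetric $H_0$ with $\Pi[H_0]>0$ near the source, and a constant $H_1>0$ with $\Pi[H_1]>0$ near the sink. The smooth function $h=(Y-3)^2/(1+(Y-3)^2)$ vanishes only at the source, equals $1$ only at the sink, and satisfies $\Theta h'=4h(1-h)$. Hence $\Pi[h^nH_1]\ge ch^nI$ for $n$ large, and $\Pi[H_0+Ch^nH_1]>0$ for $C$ large. Approximation in $C^1$ and multiplication by a constant give (\ref{escape}).

For such a symbol $H$, let $\mathrm{Op}(H)$ be the operator with symbol $e^{i\varphi}H(\arg\xi-\varphi)e^{-i\varphi}$. Here $e^{\pm i\varphi}$ act as rotations, and the functions of $(x,t)$ are placed on the left. It is a finite sum of powers of $S$, with coefficients that are polynomials in $e^{\pm2i\varphi}$. Set $\mathbf H=\mathrm{Op}(H)$ and $\tilde a=a+T^{-1}$, and consider the quadratic form of
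\[
[D_t,\mathbf H]-\cA\mathbf H-\mathbf H\cA^*
\]
on an odd function $\phi$. By (\ref{comm}) and (\ref{defA}), this operator is a finite sum of products of $S^{\pm1}$, constant matrices and multiplications.

Replace $\Omega,d,q,D_t\varphi$ by $-3a,Zae^{2i\varphi},ae^{2i\varphi},0$. Then commute the factors $a^{\pm1/2}$ and $e^{\pm2i\varphi}$ with $S^{\pm1}$. By (\ref{hyp}) and Lemma \ref{tools}, these operations change the form by at most $C(\eta_0+\eps)\int\tilde a|\phi|^2$. What remains is the expression obtained for constant coefficients, namely $a^{1/2}\mathrm{Op}(\Pi[H])a^{1/2}$. Approximate $(\Pi[H]-2I)^{1/2}$ in $C^1$ by a symmetric trigonometric polynomial and commute once more. We obtain
\[
\bigl(([D_t,\mathbf H]-\cA\mathbf H-\mathbf H\cA^*)\phi,\phi\bigr)\ge\int a|\phi|^2-C(\eta_0+\eps)\int\tilde a|\phi|^2 .
\]
Similarly, $|(\cA\phi,\phi)|\lesssim\int a|\phi|^2$.

Now let $\phi\in C_c^\infty(\T^2\times(0,T))$ be odd. Integrate over $(0,T)$ the time derivative of $(\mathbf H\phi,\phi)+c\,(t/T)\|\phi\|_{L^2}^2$. Taking first $c$ and then $\eta_0$ small, we get
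\[
\iint\tilde a|\phi|^2\lesssim\iint\tilde a^{-1}|(D_t+\cA^*)\phi|^2 .
\]
By the Hahn--Banach theorem, $(D_t-\cA)g=\cR$ has an odd solution with $\iint\tilde a|g|^2\lesssim\iint a^{-1}|\cR|^2$ whenever the right-hand side is finite. Since $u$ is Lipschitz for $t<T$, the energy identity for transport equations applies. As $\tilde a\ge T^{-1}$, it gives
\begin{equation}\label{L2}
\|g(0)\|_{L^2}^2+\iint a|g|^2\lesssim\iint a^{-1}|\cR|^2 .
\end{equation}

\subsection{Estimate on each annulus}
Give $(\T^2\setminus\{0\})\times[0,T]$ the metric $|dx|^2/|x|^2+a^2dt^2$ and the measure $d\mathfrak m=a|x|^{-2}dx\,dt$. Call an even weight $w>0$ \emph{$h$-slow} if $\log w$ is $h$-Lipschitz in this metric. Both $a$ and $W$ are $(\eps+N^{-1})$-slow. For odd functions and $4/3\le s\le4$, set
\[
\|F\|_{s,w}=\bigl\|\,w|x|F\,\bigr\|_{L^s(d\mathfrak m)},\qquad|g(t)|_{s,w}=\bigl\|\,w|x|g(t)\,\bigr\|_{L^s(dx/|x|^2)} .
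\]
For $\frac14$-slow $w$, the operator $a^{-1}\cA$ is bounded in $\|\cdot\|_{s,w}$, by (\ref{CZ}). Also $|u|\lesssim a|x|$, so $|D_t\log(w^s|x|^{s-2})|\lesssim a$. Hence, for a large constant $C'$, the solution of $D_tg+C'ag=av$, $g(0)=g_0$, satisfies
\begin{equation}\label{transp}
\sup_t|g(t)|_{s,w}+\|g\|_{s,w}\lesssim|g_0|_{s,w}+\|v\|_{s,w}.
\end{equation}
It follows that the operator
\[
\cT(g_0,v)=v-C'g-a^{-1}\cA g=a^{-1}(D_t-\cA)g
\]
is bounded for all such $(s,w)$. Let $\cT^*$ be its adjoint for $(s,w)=(2,1)$. Since $(s',1/w)$ is dual to $(s,w)$, $\cT^*$ is also bounded for all such $(s,w)$.

By (\ref{L2}), $\cT\cT^*$ is invertible for $(s,w)=(2,1)$, with a uniform bound. After complexification, apply Theorem \ref{shn} to the couple with indices $(4/3,1/w)$ and $(4,w)$. Its intermediate spaces have indices $1/s=3/4-\vartheta/2$ and $w^{2\vartheta-1}$. We find $r_0>2$ and, for each $r\in(2,r_0]$, a number $c_r\simeq r-2$ with the following property: the right inverse $\cT^*(\cT\cT^*)^{-1}$ is uniformly bounded for the indices $(r,w)$, for all $2c_r$-slow weights $w$. On compactly supported functions it does not depend on $w$.

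For any $(x_0,t_0)$ take
\begin{equation}\label{weight}
w=W^{-1}\exp\bigl(-c_r\,\mathrm{dist}(\,\cdot\,,\{(\pm x_0,t_0)\})\bigr).
\end{equation}
On the ball of radius $l$ about $(x_0,t_0)$ we have $|\log(|x|/|x_0|)|\le l$, and $a$ varies by a factor at most $e^{(\eps+1/N)l}$. This ball therefore has measure at most $C(1+l)^2e^{2(\eps+1/N)l}$. Using also $a\gtrsim1$ for the term in $h_2$, we get
\begin{equation}\label{source}
[\cR]_k\le W_k(h_1a_k+h_2)\ \mbox{ for all }k,t\quad\Longrightarrow\quad\|a^{-1}\cR\|_{r,w}\lesssim h_1+h_2T^{1/r}.
\end{equation}
If $\cR$ is supported away from $x=0$, the right inverse and (\ref{transp}) give a single solution $g$ with $|g(t_0)|_{r,w}\lesssim h_1+h_2T^{1/r}$ for every $(x_0,t_0)$. This is the required estimate. For general $\cR$, truncate near $x=0$ and take a weak limit. This proves Proposition \ref{linear}. \fin

\section{Proof of Theorem \ref{main}}
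\subsection{Construction of the layers}
Fix a smooth odd divergence-free field $v$ with $(\Omega,d)=(-3,Z)$ at the origin. Let $\cK$ be the set of pairs $(h,R)$, where $h$ is even and complex-valued and $R$ is odd and divergence-free, such that on $[0,T]$
\begin{eqnarray}
&&|\langle h\rangle|\le\delta\eps,\qquad[\nabla h]_k\le\delta\eps W_k,\qquad e^k[\partial_th]_k\le C_2\delta a_k+Ma_k^{1/2},\label{Kh}\\
&&\|R-v\|_{W^{2,r}}\le\delta,\qquad\|\partial_tR\|_{L^r}\le M_1 .\label{KR}
\end{eqnarray}
The constant $C_2$ depends only on $\beta$ and is fixed in Section 4.5. The set $\cK$ is convex. It is compact and metrizable for the locally uniform convergence of $h$ on $(\T^2\setminus\{0\})\times[0,T]$ and the convergence of $R$ in $C([0,T];C^1)$.

Let $(h,R)\in\cK$. Extend it continuously to $t\in\R$, keeping it constant in time for $t\le0$ and for $t\ge T$. Let $\bar h_k(t)$ be the average of $h$ on $O_k$, and set
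\[
h^{(k)}=\bar h_k+\zeta(e^k|x|)(h-\bar h_k),
\]
where $\zeta$ is smooth, $\zeta=0$ on $[0,1/2]$ and $\zeta=1$ on $[1,\infty)$.

We define the layers $F_k$ by induction. Given $F_j$ for $j<k$, put
\[
z^{(k)}=h^{(k)}+\sum_{j<k}F_j,\qquad z_k(t)=z^{(k)}(0,t),\qquad V_k(t)=\nabla\bigl(R+U[e^{z^{(k)}}]\bigr)(0,t).
\]
Let $\Omega_k$, $d_k$, $q_k=e^{z_k}$, $\varphi_k=\Im z_k/2$, $E_k$ and $\rho_k$ be the quantities attached to this homogeneous state in Section 2.1. For $t\ge t_k$ set
\[
e_k=\frac{E_k}{\lambda_k}-Z,\qquad\mu_k=\frac{|q_k|}{\lambda_k}-1,\qquad\kappa_k=\frac{\Im\rho_k}{2\lambda_k},
\]
and let these three functions vanish for $t<t_k$. We shall see that $b_k(t)=(e_k,\mu_k,\kappa_k)(t/\lambda_k)$ is small. Lemmas \ref{pert} and \ref{control} then provide waves and amplitudes.

Let $k_0=\lceil\eps^{-1/2}\rceil$ and $D_k=\lambda_k(t-t_k)$. Set $\chi_k=\min(1,(D_k)_+/\sqrt N)$ for $k\ge k_0$ and $\chi_k=0$ for $k<k_0$. Take an even real Schwartz function $\Psi$ with $\Psi(0)=1$ and spectrum in $\{1\le|\cdot|\le2\}$. Take a smooth cutoff $\zeta_L$, equal to $1$ on $[-L,L]$, supported in $[-L-1,L+1]$, with derivatives bounded independently of $L$. We define $F_k$ as the periodization of
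\begin{equation}\label{layer}
\eps\chi_k(t)\sum_\pm\int c_\pm(s)\,\zeta_L(\lambda_kt-s)\,f^{s,\pm}(\lambda_kt)\,\Psi(e^k\xi^{s,\pm}\cdot x)\,ds,
\end{equation}
where $\xi^{s,\pm}=(|\xi|e^{i\theta})^{s,\pm}(\lambda_kt)\,e^{i\varphi_k(t)}$.

By Lemma \ref{pert}(ii), the map $(l,s)\mapsto l\,\xi^{s,\pm}$ is injective for $1\le|l|\le2$, with Jacobian of modulus $\simeq1$. The Fourier transform of (\ref{layer}) is therefore smooth and compactly supported away from $0$. Before periodization,
\begin{equation}\label{Fk}
\sum_{j\le2}e^{-jk}|\nabla^jF_k|+\lambda_k^{-1}|\partial_tF_k|\lesssim\eps e^{CL}(1+e^k|x|)^{-5},
\end{equation}
and the same holds for $S^{\pm1}F_k$ and $S^{\pm2}F_k$. In particular $F_k$ is even and has mean zero. Since $k\ge k_0$, periodization changes the values at the origin by a negligible amount.

\subsection{Estimate on $z_k$ and $V_k$}
\begin{lemma}\label{chain}
For all $k$ we have $\|b_k\|\lesssim\eta$, so that all layers are defined. For $t\in[0,T]\cup[t_k,\infty)$,
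\begin{eqnarray*}
&&|\Omega_k+3a_k|+|E_k-Za_k|+\bigl||q_k|-a_k\bigr|\lesssim\eta a_k,\qquad|\varphi_k'|\lesssim\eta a_k+Ma_k^{1/2},\\
&&|z_{k+1}-z_k|\lesssim\eps W_k,\qquad|V_{k+1}-V_k|\lesssim\eps a_kW_k .
\end{eqnarray*}
\end{lemma}

{\it Proof.} We argue by induction on $k$, and include in the induction the bounds
\begin{equation}\label{boot}
|e_k|\le(C_1+1)\eta,\qquad|\mu_k|\le(C_1+3)\eta .
\end{equation}
For $k=0$, the pair $(V_0,q_0)$ is within $O(\delta)$ of (\ref{ref}).

\emph{Increments.} From (\ref{Kh}), (\ref{Fk}) and (\ref{Mor}),
\begin{equation}\label{zk}
[\nabla z^{(k)}]_j\lesssim\eps e^{CL}W_je^{-(j-k)_+/2},\qquad\sup_{O_j}|z^{(k)}-z_{\min(j,k)}|\lesssim\eps e^{CL}.
\end{equation}
The function $H_k=h^{(k+1)}-h^{(k)}$ is supported in $|x|\le e^{-k}$ and is constant for $|x|\le e^{-k-2}$. It satisfies $|H_k|+[\nabla H_k]_j\lesssim\delta\eps W_k$. Write
\[
e^{z^{(k+1)}}-e^{z^{(k)}}-q_kF_k=(e^{z^{(k)}}-q_k)F_k+e^{z^{(k)}}(e^{F_k+H_k}-1-F_k).
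\]
On $O_j$ we have $|e^{z^{(k)}}-q_k|\lesssim\eps e^{CL}(1+|j-k|)a_k$, and $W_k=1$ whenever $F_k\ne0$. So the seminorms $[\,\cdot\,]_j$ of the gradient of the right-hand side have a sum bounded by $C(\delta\eps+\eps^2e^{CL})a_kW_k$. Removing $\zeta_L$ at the origin costs a relative error $O(e^{-cL})$. By Lemma \ref{tools}, (\ref{resp}) and (\ref{order}),
\begin{equation}\label{incr}
\begin{array}{rcl}
z_{k+1}-z_k&=&\eps\chi_k\Phi+O(\delta\eps W_k),\\[1mm]
\Omega_{k+1}-\Omega_k&=&\eps\chi_k|q_k|\Lambda+O(\delta\eps a_kW_k),\\[1mm]
d_{k+1}-d_k&=&\eps\chi_kq_k\Xi+O(\delta\eps a_kW_k),\\[1mm]
E_{k+1}-E_k&=&\eps\chi_k\lambda_k\cG+O(\delta\eps a_kW_k).
\end{array}
\end{equation}
Here $\Phi,\Lambda,\Xi,\cG$ are computed for $b_k$ and evaluated at $\lambda_kt$. This gives the last two bounds of the lemma. It also gives $e_k,\mu_k=O(\delta)$ for $k\le k_0$.

\emph{The defect.} Let $B_k=2i\Omega_k+2E_k-2|q_k|$. By (\ref{layer}), (\ref{incr}) and (\ref{Phi}), both $\partial_tF_k(0,t)$ and $B_{k+1}-B_k$ equal
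\[
\eps\chi_k\lambda_k\Phi'+O(\delta\eps a_kW_k),
\]
and $\Phi'=O(\eta)$ by Lemma \ref{control}. Since $z_k=\bar h_k+\sum_{j<k}F_j(0,\cdot)$ and $\rho_k=z_k'-B_k$, summation with (\ref{sums}) yields
\begin{equation}\label{rhok}
\rho_k=\bar h_k'+O(\delta a_k),\qquad B_k=O(\eta a_k).
\end{equation}
This gives the bound on $\varphi_k'$. Recall that $\bar h'_k$ vanishes outside $[0,T]$. By (\ref{Kh}), on every subinterval of $[t_k,\infty)$ of length $1/\lambda_k$,
\begin{equation}\label{rhosmall}
\int|\rho_k|\,dt\lesssim\delta+M\lambda_k^{1/2}\min(T,\lambda_k^{-1})\le\delta+MT^{1/2}\lesssim\delta .
\end{equation}
Together with (\ref{boot}), this gives $\|b_k\|\lesssim\eta$.

\emph{Estimate on $\mu_k$.} In the time variable $\lambda_kt$, and for $t>t_k$, (\ref{defrho}) gives
\[
\mu_k'=(1+\mu_k)\bigl(2\Re e_k-2\mu_k+\Re\rho_k/\lambda_k\bigr).
\]
Thus $\tilde\mu_k'+2\tilde\mu_k=O(\eta^2+|\rho_k|/\lambda_k)$, and by (\ref{rhosmall})
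\begin{equation}\label{mut}
|\tilde\mu_k|\lesssim\delta+\eta^2+\eta e^{-2D_k}\qquad(t\ge t_k).
\end{equation}
For $t\ge t_i$ and $j\le i$ we have
\begin{equation}\label{dist}
D_j(t)\ge N(1-e^{-\eps(i-j)}).
\end{equation}
Take $j=\max\bigl(k_0,\,i-\lceil3/(\eps\sqrt N)\rceil\bigr)$. Either $j=k_0$ or $D_j\ge\sqrt N$. In both cases $|\mu_j|\le(C_1+2)\eta$, because $\int k_*=1$. By (\ref{incr}), $|\mu_i-\mu_j|\lesssim N^{-1/2}$. This propagates the second bound in (\ref{boot}).

\emph{Estimate on $e_k$.} Let $k\ge k_0$ and $t\ge t_{k+1}$. By (\ref{incr}), Lemma \ref{control}, (\ref{rhosmall}) and (\ref{mut}),
\[
e_{k+1}=e_k+\eps(\chi_k\cG-Z-e_k)+O(\delta\eps)=P_ke_k+\eps\,O(\delta+\eta^2+\varkappa_k),
\]
where $\varkappa_k=\exp(-c(D_k-\sqrt N)_+)$.

Let $n=\lceil3\eps^{-1}\log(2C_1)\rceil$, and suppose that $|e_k|\le\eta$, as holds for $k=k_0$. For $k\le i\le k+n$, put $e_i^{\rm lin}=P_{i-1}\cdots P_ke_k$ and $\Delta_i=(e_i-e_i^{\rm lin})\mathbf 1_{t\ge t_i}$. The values of $e_i^{\rm lin}$ before $t_i$ contribute $O(\varkappa_i)$ to $\cM_i*e_i^{\rm lin}$. Hence, for $t\ge t_{i+1}$,
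\[
|\Delta_{i+1}(t)|\le|\Delta_i(t)|+C\eps\bigl(\|\Delta_i\|_{L^\infty}+\delta+\eta^2+\varkappa_i(t)\bigr).
\]
By (\ref{dist}), $\eps\sum_{k\le j<i}\varkappa_j(t)\lesssim N^{-1/2}$ for $t\ge t_i$. We sum at fixed $t$ and then apply Gronwall's lemma. Since $n\eps\lesssim1$,
\[
\|\Delta_i\|_{L^\infty}\le C(\delta+\eta^2+N^{-1/2})\le\eta/2 .
\]
Lemma \ref{stable} now gives $|e_i|\le(C_1+1)\eta$ and $|e_{k+n}|\le\eta$. The argument can be restarted from $k+n$, which proves (\ref{boot}).

\emph{Times $0\le t<t_k$.} Let $j$ be the last index with $t_j\le t$. Then $\lambda_j=(1+O(\eps))a_k(t)$, and $\chi_i(t)=0$ for $i>j$. By (\ref{incr}) and (\ref{sums}), $(V_k,q_k)$ differs from $(V_j,q_j)$ by $O(\delta a_k)$. Finally, in all cases the bound on $\Omega_k$ follows from $B_k=O(\eta a_k)$. \fin

We now define
\[
F=\sum_kF_k,\qquad z=h+F,\qquad q=e^z,\qquad u=U[q]+R .
\]
As in (\ref{zk}), $[\nabla z]_k\lesssim\eps e^{CL}W_k$ and $[\nabla(q-e^{z^{(k)}})]_j\lesssim\eps e^{CL}a_je^{-(k-j)_+/2}$. Lemma \ref{tools} and (\ref{KR}) then give, on $O_k\times[0,T)$,
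\begin{equation}\label{fields}
\begin{array}{c}
|z-z_k|\lesssim\eps e^{CL},\qquad|\nabla u-V_k|\lesssim\eps e^{CL}a_k+e^{-k(1-2/r)},\\[1mm]
[\nabla q]_k+[\nabla^2u]_k\lesssim a_kW_k .
\end{array}
\end{equation}
Here we used $e^{-k(1-2/r)}\le W_k$.

Let $\varphi(x,t)$ be the piecewise affine function of $\log|x|$ that equals $\varphi_k(t)$ at $|x|=e^{-k}$ and is constant for $|x|\ge1$. Lemma \ref{chain} and (\ref{fields}) yield
\begin{equation}\label{tube}
\begin{array}{l}
|q-ae^{2i\varphi}|\lesssim\eta a,\qquad|\Omega+3a|+|d-Zae^{2i\varphi}|\lesssim\eta a+1,\\[1mm]
|x||\nabla\varphi|\lesssim\eps,\qquad|D_t\varphi|\le C\eta a+C_M .
\end{array}
\end{equation}
Since $\eta$ and $T$ are small, the hypotheses (\ref{hyp}) hold.

\subsection{Estimate on $p$}
\begin{lemma}\label{lemp}
The solution of (\ref{eqp}) with $p(0)=c_0$ exists on $[0,T)$. It satisfies $0<p\le C_*$ and $[\nabla p]_k+[\nabla\ell]_k\le C_*W_k$.
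\end{lemma}

{\it Proof.} At $p=0$ the right-hand side of (\ref{eqp}) is nonnegative, by the restrictions on $\alpha$. So $p$ stays positive. For $p\ge c_0$ the right-hand side is at most $Cp$, because $\Re E\ge-C$. This gives the upper bound.

Differentiating (\ref{eqp}), we get
\[
D_t\nabla p+(\nabla u)^T\nabla p+\mathfrak d\,\nabla p=\mathfrak f,
\]
where $\mathfrak d\ge(2-C\eta)a-C_*$ by (\ref{tube}) and $[\mathfrak f]_k\le C_*a_kW_k$ by (\ref{fields}). The transposed velocity gradient of (\ref{ref}) has eigenvalues $\pm1$. Choose a Euclidean norm for which its eigenvectors are orthogonal, and let $P$ be this norm of $e^{-i\varphi}\nabla p$. By (\ref{tube}),
\[
D_tP+\tfrac12aP\le C_MP+C|\mathfrak f| .
\]
Multiply by $w^r|x|^{r-2}P^{r-1}$, with $w$ as in (\ref{weight}), and integrate. For $r$ close to $2$, the logarithmic derivative of the weight along the flow is a small multiple of $a$. Since $P(0)=0$ and $C_MT\le1$, (\ref{source}) gives $\sup_t|\nabla p(t)|_{r,w}\le C_*$. This is the bound on $\nabla p$. The bound on $\nabla\ell$ follows from (\ref{fields}). \fin

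\subsection{Estimate on the residual}
By (\ref{ident}), applying $\db$ to (\ref{eqz}) gives the equation $(D_t-\cA)\db h=\cR$, where
\[
\cR=2i\db\Omega_R+2\frac{\bar q}{|q|}\db d_R+\db\ell-(D_t-\cA)\db F .
\]

\begin{lemma}\label{resid}
$[\cR]_j\le\delta^2\eps\,a_jW_j+C_*W_j$.
\end{lemma}

{\it Proof.} The first three terms contribute at most $C_*W_j$, by (\ref{KR}) and Lemma \ref{lemp}. The periodic images of the layers, and the corresponding terms in the equations below, are $O(C_*e^{-2k})$ by (\ref{Fk}). Their sum also contributes at most $C_*W_j$.

Let $g_k=\db F_k$ and $\cA_k=\cA[\Omega_k,d_k,q_k]$. For $t\ge t_k$ write $(D_t-\cA)g_k=\mathrm I_k+\mathrm{II}_k$, where
\[
\mathrm I_k=(u-V_kx)\cdot\nabla g_k-(\cA-\cA_k)g_k,\qquad\mathrm{II}_k=(\partial_t+V_kx\cdot\nabla-\cA_k)g_k .
\]
By Lemma \ref{chain} and (\ref{fields}), on $O_j$,
\[
|\nabla u-V_k|+\frac{|u-V_kx|}{|x|}+|q-q_k|+\lambda_k|z-z_k|\lesssim\eps e^{CL}\lambda_ke^{|j-k|/4}+W_j .
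\]
With (\ref{Fk}) and (\ref{CZ}) this gives
\[
[\mathrm I_k]_j\lesssim(\eps^2e^{CL}\lambda_k+C_*W_j)\,e^{-|j-k|/2}.
\]

Each wave in (\ref{layer}) solves the frozen equation exactly. So $\mathrm{II}_k$ consists of the two terms in which $\partial_t$ falls on $\chi_k$ or on $\zeta_L$. The first has seminorms $O(\eps\lambda_ke^{CL}N^{-1/2}e^{-|j-k|})$.

For the second we have two bounds. By Plancherel's theorem and the Jacobian bound used for (\ref{Fk}), the square of its $L^2(\R^2)$ norm is at most
\[
C\eps^2\lambda_k^2\sum_\pm\int_{|\lambda_kt-s|\ge L}|\xi^{s,\pm}|^2|f^{s,\pm}|^2\,ds\lesssim\eps^2\lambda_k^2e^{-2cL}.
\]
This is where Lemma \ref{pert}(i), and hence $\varsigma_+>1$, is needed. Also, as in (\ref{Fk}), its product with $|x|$ is $O(\eps\lambda_ke^{CL}e^{-|j-k|})$ on $O_j$. The exponents $c$ and $C$ in these two bounds do not depend on $r$. If $r$ is close enough to $2$, H\"older's inequality therefore bounds the seminorms of this term by $C\eps\lambda_ke^{-cL/2}e^{-(1-2/r)|j-k|}$. This is the last restriction on $r$.

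For $t\ge t_k$ we have $\lambda_k=a_kW_k\le e^{2\eps|j-k|}a_jW_j$. Summing over $k$, we obtain
\[
[\cR]_j\le C\bigl(e^{-cL/2}+e^{CL}(N^{-1/2}+\eps)\bigr)\eps a_jW_j+C_*W_j ,
\]
and (\ref{order}) gives the result. \fin

\subsection{Fixed point and blow-up}
To $(h,R)\in\cK$ we associate the set of all $(\tilde h,\tilde R)\in\cK$ that solve
\begin{eqnarray}
&&(D_t-\cA)\db\tilde h=\cR,\qquad\langle\tilde h\rangle(t)=\int_0^t\langle2i\Omega+2E-2|q|+\ell\rangle\,dt',\label{newh}\\
&&\partial_t\tilde R-\nu\Delta\tilde R=-\partial_tU[q]-\mathcal P(u\cdot\nabla u),\qquad\tilde R(0)=v .\label{newR}
\end{eqnarray}
Here $\mathcal P$ is the Leray projector, and all coefficients and right-hand sides are those constructed from $(h,R)$. This set is convex.

\emph{It is not empty.} Proposition \ref{linear} and Lemma \ref{resid} give an odd solution $g$ of $(D_t-\cA)g=\cR$. Let $\tilde h$ be the even function with $\db\tilde h=g$ and with the mean prescribed in (\ref{newh}). By (\ref{CZ}),
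\[
[\nabla\tilde h]_k\le CW_k(\delta^2\eps+C_*T^{1/r})\le\delta\eps W_k,\qquad|\langle\tilde h\rangle|\le C_*T\le\delta\eps .
\]
Next, $\db D_t\tilde h=\cA g+\cR+d\,Sg-i\Omega g$. Hence $[\nabla D_t\tilde h]_k\le C\delta\eps a_kW_k+C_*W_k$, and also $|\langle D_t\tilde h\rangle|\le C_*$. We have $\sum_{j\le k}W_j\le C_*a_k^{1/2}$. So (\ref{Mor}) and (\ref{sums}) give
\[
|D_t\tilde h|\le C\delta a_k+C_*a_k^{1/2}\quad\mbox{on }O_k .
\]
Moreover $e^k[u\cdot\nabla\tilde h]_k\lesssim\delta\eps a_k$. The constant $C$ here comes only from Lemma \ref{tools} and the bound $|\nabla u|+|q|\lesssim a$, so it does not depend on $C_2$. The constant $C_*$ does not depend on $M$. Choosing $C_2$ and $M$ accordingly, we obtain (\ref{Kh}) for $\tilde h$.

By (\ref{Kh}) and (\ref{Fk}), $e^k[\partial_tq]_k\le C_M\lambda_k^2$. Since $\eps$ is small, $\partial_tq$ is bounded in $L^r$. By (\ref{fields}), so is $\nabla(u\cdot\nabla u)$. The right-hand side of (\ref{newR}) is therefore bounded by $C_M$ in $L^\infty(0,T;W^{1,r})$. The heat semigroup estimates give $\|\tilde R-v\|_{W^{2,r}}\le C_MT^{1/2}$ and $\|\partial_t\tilde R\|_{L^r}\le C_M$. Thus (\ref{KR}) holds.

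\emph{The graph is closed.} Let $(h_n,R_n)\to(h,R)$ in $\cK$. We check by induction on $k$ that the layers converge. If the earlier layers converge, then $z_k$ and $V_k$ converge locally uniformly in time, and $b_k$ converges weakly-$*$ in $L^\infty$. The system (\ref{mode}) is affine in $b$. By Ascoli's theorem and local uniqueness in Lemma \ref{pert}, the waves converge, and so does $F_k$.

The uniform bounds then show that $z$, $\nabla u$ and $p$ converge locally uniformly away from $x=0$. For $T'<T$ they are uniformly bounded on $\T^2\times[0,T']$, and their gradients converge weakly in $L^2$ there, because $W_k\le Ne^{-\eps k}/(T-T')$. This is enough to pass to the limit in (\ref{newh}) and (\ref{newR}) in the sense of distributions.

By the Kakutani--Fan--Glicksberg theorem \cite{Gl}, a set-valued self-map of a compact convex subset of a locally convex space has a fixed point if its values are nonempty and convex and its graph is closed. Let $(h,R)$ be a fixed point.

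Then (\ref{newR}) is (\ref{equ}). By (\ref{ident}) and (\ref{newh}), the difference of the two sides of (\ref{eqz}) is annihilated by $\db$ and has mean zero, so it vanishes. Equation (\ref{eqp}) holds by construction. Hence $u$ and
\[
\tau=\frac\omega\alpha\left[(p+|q|-c_0)I+\begin{pmatrix}\Re q&\Im q\\ \Im q&-\Re q\end{pmatrix}\right]
\]
solve (\ref{sys}). The smallest eigenvalue of $\mathbf C$ is $p/c_0$. It is positive, and it equals $1$ at $t=0$.

For $t\le T'<T$, (\ref{fields}) and Lemma \ref{lemp} give $[\nabla\tau]_k+[\nabla^2u]_k\le C(T')e^{-\eps k}$. Since $(2+\eps)(1-\eps)<2$ and $2+\eps\le r$, both $\nabla\tau$ and $\nabla^2u$ are bounded in $L^{2+\eps}$. So the solution is strong. Estimate (\ref{rate}) follows from (\ref{tube}) and $p\le C_*$.

Finally, let $(u^\flat,\tau^\flat)$ be the difference of two strong solutions with the same data. In the $L^2$ energy estimate, the only term with an unbounded coefficient satisfies
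\[
\|u^\flat\cdot\nabla\tau\|_{L^2}\le C(\eps)\|u^\flat\|_{H^1}\|\nabla\tau\|_{L^{2+\eps}} .
\]
The terms containing $\nabla u^\flat$ are absorbed by the viscosity, and Gronwall's lemma gives uniqueness. This completes the proof of Theorem \ref{main}. \fin

\subsection{Proof of Corollary \ref{coro}}
Take $\eps<2/s$. By (\ref{tube}) and $p(0)=c_0$, the data of Theorem \ref{main} satisfy $|\nabla u_0|+(\alpha/\omega)|\tau_0|\le C|x|^{-\eps}$, with $C$ independent of $\Rey$ and $\We$. Let $(u,\tau)$ be the solution obtained for the parameters $(\lambda\Rey,\lambda\We)$. Then $\lambda(u,\tau)(x,\lambda t)$ solves (\ref{sys}) with parameters $(\Rey,\We)$, and its data are as small as we wish when $\lambda$ is small. On $\T^3$, extend the solution independently of $x_3$, with $u_3=0$ and $\tau_{i3}=0$. \fin

\end{document}
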